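# The optimal parameterized approximation ratio for norm clustering on a class of metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Abbasi et al. (FOCS 2023) gave an efficient parameterized approximation scheme (EPAS) for $k$-clustering with any monotone norm objective on metrics of bounded scatter dimension. They asked for a "dream result": one metric-oblivious algorithm that attains, on each class of metrics, the best ratio possible in FPT time.

We identify a metric invariant $\gamma$ that governs this question. On every class closed under subspaces and far-apart copies, ratios above $\gamma$ are attainable with $O_k(\log n)$ oracle queries to the norm, and ratios below $\gamma$ require $n^{\Omega(k)}$ queries. One oblivious algorithm attains $\gamma+\varepsilon$. It runs in FPT time whenever the class has bounded shattering at every precision, which includes $\ell_q$ of unbounded dimension for all $1\le q<\infty$.

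Without any shattering assumption, we characterize exactly which of these classes admit an EPAS. The condition is strictly weaker than bounded scatter dimension. For discrete Euclidean space the optimal ratio is $\sqrt2$. The previous bounds, for socially fair $k$-median, were $\sqrt{3/2}$ and about $2.998$.

## 1. Introduction

A *space* $M=(P,F,d)$ consists of finite nonempty sets of clients $P$ and centers $F$, with a metric $d$ on $P\cup F$. Put $n=|P|+|F|$. A *solution* is a nonempty set $X$ of at most $k$ centers, also written as a $k$-tuple with repetitions. Its distance vector is $d_X=(d(p,X))_{p\in P}$. **Norm $k$-Clustering** asks to minimize $f(d_X)$ for a given monotone norm $f$, which need not be symmetric.

As in [1], $f$ is given by an oracle (see Section 2). An algorithm *achieves ratio $c$* if it returns a $c$-approximation with probability at least $2/3$. *FPT time* means $g(k)n^{O(1)}$, where $g$ is any function, which may depend on the class and the ratio. An EPAS achieves every ratio $1+\varepsilon$ in time $g(k,\varepsilon)n^{O(1)}$.

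### Previous results

Abbasi et al. [1] proved that bounded (algorithmic) $\varepsilon$-scatter dimension gives an EPAS. Bourneuf and Pilipczuk [4] bounded this dimension for minor-free graphs. Filtser et al. [8] extended the approach to fat-minor-free graphs, with an additive error. These are all sufficient conditions, and I know of no earlier matching necessary condition.

Beyond the EPAS regime, results concern individual classes. In general metrics, the FPT threshold is $3$ for socially fair $k$-median [9]; see also [7] for capacitated norm objectives. In high-dimensional discrete Euclidean space, the best bounds I know for socially fair $k$-median are hardness of $\sqrt{3/2}-\varepsilon$ and ratio $3(1-\eta_0)$ with $\eta_0>0.0006$ [2].

### Two invariants

Let $c\ge1$, and let $\mathcal M$ be a class of spaces.

**Definition (obstruction).** A *$c$-obstruction of width $k$ and length $m$* is a sequence of solutions $X_1,\dots,X_m$, each of size at most $k$, with the following property. For every nonempty $X\subseteq\bigcup_aX_a$ with $|X|\le k$, there is $w\in\mathbb R_{\ge0}^P$ such that
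$$w\cdot d_X>c\;w\cdot d_{X_b}\qquad\text{for all but at most $k$ indices }b.$$
Let $\gamma(\mathcal M)$ be the supremum of $1$ and all $c$ for which $\mathcal M$ contains arbitrarily long $c$-obstructions of some fixed width.

**Definition (reversible scattering).** A *reversible $c$-scattering* is a sequence of centers $x_1,\dots,x_m$ for which there are clients $p_a,p'_a$ with
$$d(p_a,x_a)>c\,d(p_a,x_b)\quad(b>a),\qquad d(p'_a,x_a)>c\,d(p'_a,x_b)\quad(b<a).$$
Let $\rho(\mathcal M)$ be the supremum of $1$ and all $c$ for which $\mathcal M$ contains arbitrarily long reversible $c$-scatterings.

The second definition asks for a scattering in the sense of [1], with no prescribed radius, in both directions at once. It is related to the comatchings and double ladders that Kluk et al. [12] use for coresets. Both kinds of sequence are preserved under taking subsequences.

Call $\mathcal M$ **closed** if:

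- it is closed under deleting clients and centers; and
- for all $M\in\mathcal M$, $K$ and $R$, it contains a space made of $K$ isometric copies of $M$ at mutual distance at least $R$.

Examples are all metrics, planar metrics, bounded-treewidth metrics, and the finite subsets of any nonzero normed space. Only the lower bounds need this assumption.

Clients $p_1,\dots,p_D$ with radii $r_j\ge0$ are *$\beta$-shattered* if, for every $I\subseteq[D]$, some center $x$ has $d(p_j,x)\le r_j$ for $j\in I$ and $d(p_j,x)>\beta r_j$ for $j\notin I$. Call $\mathcal M$ **tame** if $D$ is bounded for each $\beta>1$. For example, a class whose balls have bounded VC-dimension is tame, because their dual VC-dimension is also bounded.

### Results

Algorithms A and B below receive only the instance and the desired ratio. They know nothing about $\mathcal M$.

**Theorem 1 (exact threshold).** Let $\mathcal M$ be any class.

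(a) Algorithm B achieves every ratio above $\gamma(\mathcal M)$ with $g(k)\log n$ queries. If $\mathcal M$ is tame, it runs in FPT time.

(b) Suppose $\mathcal M$ is closed and $1\le c<\gamma(\mathcal M)$. Then there are $\alpha>0$ and infinitely many $k$ for which no randomized algorithm achieves ratio $c$ with $O_k(n^{\alpha k})$ queries, whatever its running time.

**Theorem 2 (FPT time on every class).** On any class $\mathcal M$, Algorithm A achieves every ratio above $\rho(\mathcal M)$ in FPT time. Moreover,
$$\frac{2\rho}{\rho+1}\le\gamma\le\rho\le3 .$$

**Corollary 3 (EPAS dichotomy).** Norm $k$-Clustering has an EPAS on a closed class $\mathcal M$ if and only if $\rho(\mathcal M)=1$. Some closed classes with $\rho=1$ have unbounded algorithmic scatter dimension.

**Theorem 4 (concrete classes).** For general metrics, $\gamma=\rho=3$. For finite subsets of $\ell_q$ with $1\le q\le2$,
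$$\gamma=\rho=2^{1/q}.$$
In these cases every smaller ratio is W[1]-hard, already for socially fair $k$-median. For every $1\le q<\infty$, the finite subsets of $\ell_q$ form a tame class, so Algorithm B is optimal on them.

**Scope.** These theorems prove the dream result of [1] for every closed class that is tame or has $\gamma=\rho$. For the remaining closed classes I determine the query threshold exactly, but only locate the time threshold in $[\gamma,\rho]$. Theorem 2 gives $\rho-1\le4(\gamma-1)$ there. The thresholds concern the family of all monotone norms, and a particular norm can be easier. Center sets are finite throughout. The dependence on $k$ is far worse than in [1].

## 2. Conventions

On a query $z\ge0$, the oracle returns $f(z)$ and a subgradient. This is a vector $w\ge0$ with $w\cdot z=f(z)$ and $w\cdot z'\le f(z')$ for all $z'\ge0$. Queries and real arithmetic have unit cost.

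For the algorithms, assume $n\ge10$ and $\mathrm{OPT}>0$; the other cases are trivial. Fix an optimal solution $O$. For a solution $X$, let $w_X$ be the oracle's subgradient at $d_X$. Following [1], define a probability distribution on clients by
$$\pi_X(p)=\frac{w_X(p)\,d(p,X)}{f(d_X)}.$$
Note that $w_X\cdot d_O\le\mathrm{OPT}$.

With only a value oracle, one computes approximate subgradients as in [1] and replaces $f(d_X)$ by $w_X\cdot d_X$ in the analysis. This costs a factor $1+\varepsilon$ in the ratio and a polynomial factor in time and queries. The lower bound holds for both oracles.

## 3. Reversible scatterings

Fix $c\ge1$ and $\ell$. A center $x$ *dominates* a sequence of centers $(z_b)_{b\in I}$ if, for every client $p$, fewer than $\ell$ indices $b\in I$ satisfy $d(p,x)>c\,d(p,z_b)$. Domination passes to subsequences.

**Lemma 5.** For every $s$ there is $R(s)>s$, depending only on $s$ and $\ell$, with the following property. If $M$ has no reversible $c$-scattering of length $\ell$, then in every sequence of $R(s)$ centers, some term dominates a subsequence formed by $s$ of the other terms.

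*Proof.* Color each set of $\ell+1$ indices with two bits. The first bit is $1$ if some client is more than $c$ times as far from the first of these centers as from each of the other $\ell$. The second bit is defined in the same way for the last center. Ramsey's theorem gives a homogeneous set $H$ of size $\max(s+1,3\ell)$.

If the first bit is $0$ on $H$, the first term of $H$ dominates the rest. If the second bit is $0$, the last term does. If both are $1$, the terms in positions $\ell+1,\dots,2\ell$ of $H$ form a reversible $c$-scattering. To see this, apply the two bits to each such term together with its $\ell$ successors, and with its $\ell$ predecessors. ∎

**Lemma 6.** Let $c>1$ and $\kappa=(c-1)/2$. Delete the first two and last two terms of a reversible $c$-scattering of length at least $6$. Let $\Delta$ be the diameter of the remaining centers. Then, for remaining indices $a\ne b$,
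$$\kappa^2\Delta<d(x_a,x_b)\le\Delta,\qquad d(p_a,x_a),\ d(p'_a,x_a)>\kappa\Delta/2. \tag{1}$$
Also, there is no reversible $3$-scattering of length $3$.

*Proof.* Consider a reversible $c$-scattering of any length $m$. Let $a<b$ and $r_a=\max_{j>a}d(p_a,x_j)$. Then
$$d(x_a,x_b)\ge d(p_a,x_a)-r_a>(c-1)r_a\ge\kappa\operatorname{diam}\{x_{a+1},\dots,x_m\}.$$
Symmetrically, $d(x_a,x_b)>\kappa\operatorname{diam}\{x_1,\dots,x_{b-1}\}$. For $c=m=3$, these give the contradiction $d(x_1,x_2)>d(x_2,x_3)>d(x_1,x_2)$.

For $m\ge6$ they give $d(x_{m-1},x_m)>\kappa\Delta$. For $a\le m-2$ and $b>a$, it follows that $d(x_a,x_b)>\kappa^2\Delta$ and
$$d(p_a,x_a)>r_a\ge d(x_{m-1},x_m)/2>\kappa\Delta/2.$$
The bound for $p'_a$ is symmetric. ∎

**Proposition 7.** For every class, $2\rho/(\rho+1)\le\gamma\le\rho\le3$.

*Proof.* Lemma 6 gives $\rho\le3$.

*The bound $\gamma\le\rho$.* Let $\rho<c<c'$. Choose $\ell$ so that the class has no reversible $c$-scattering of length $\ell$. Suppose it has arbitrarily long $c'$-obstructions of width $k$.

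Apply Lemma 5 successively to the $k$ coordinates of the tuples $X_b$. For any prescribed $s$, this yields a set $I$ of $s$ indices and a tuple $X=(x_1,\dots,x_k)$ from $\bigcup_bX_b$ such that $x_i$ dominates the $i$-th coordinates on $I$. For each client $p$, all but at most $k\ell$ indices $b\in I$ then satisfy $d(p,X)\le c\,d(p,X_b)$.

Let $w$ be the vector that the obstruction provides for $X$. Let $I'\subseteq I$ consist of $s-k$ indices where its defining inequality holds. Then
$$(s-k-k\ell)\,w\cdot d_X\le c\sum_{b\in I'}w\cdot d_{X_b}<\frac c{c'}(s-k)\,w\cdot d_X .$$
This is false for large $s$.

*The bound $\gamma\ge2\rho/(\rho+1)$.* We may assume $\rho>1$. Let $1<c<\rho$, let $\eta>0$ be small, and take a long reversible $c$-scattering satisfying (1). Put
$$u_a(b)=d(p_a,x_b)/d(p_a,x_a).$$
Then $u_a(b)\le1+2/\kappa$ always, and $u_a(b)<1/c$ for $b>a$. By Ramsey's theorem, pass to a long subsequence of odd length on which all $u_a(b)$ with $b<a$ lie in one interval $[A,A+\eta]$. Require the mirror statement for the clients $p'_a$ as well.

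Renumber, and let $a,b$ range over the even indices. Define $U_a=u_a$ if $A\le1$, and $U_a=u_{a+1}/A$ otherwise. In both cases,
$$U_a(a)\ge1,\qquad U_a(b)\le1+\eta\ \ (b<a),\qquad U_a(b)<1/c\ \ (b>a).$$
The clients $p'_a$ give functions $U'_a$ with the two sides exchanged.

Now $U_a(b)+U'_a(b)=w_a\cdot d_{x_b}$ for some $w_a\ge0$ supported on at most two clients. This quantity is at least $2$ for $b=a$, and less than $1+\eta+1/c$ otherwise. So we have arbitrarily long obstructions of width one and ratio $2/(1+\eta+1/c)$. Let $\eta\to0$ and $c\to\rho$. ∎

## 4. Algorithm A: ratio $\rho+\varepsilon$ in FPT time

The algorithm has parameters $c\ge1$ and $\varepsilon\in(0,1)$. For a solution $X$, define the set of centers that substantially improve it:
$$B_X=\bigl\{z\in F:\ \pi_X\{p: d(p,X)>c\,d(p,z)\}\ge\varepsilon/k\bigr\}.$$

**Lemma 8.**

(i) If $O\cap B_X=\emptyset$, then $f(d_X)\le c\,\mathrm{OPT}/(1-\varepsilon)$.

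(ii) If some $x\in X$ dominates $(z_b)_{b\in I}$, then at most $k\ell/\varepsilon$ indices $b\in I$ have $z_b\in B_X$.

*Proof.* (i) By a union bound over $O$, the clients with $d(p,X)\le c\,d(p,O)$ have $\pi_X$-mass at least $1-\varepsilon$. Hence $(1-\varepsilon)f(d_X)\le c\,w_X\cdot d_O\le c\,\mathrm{OPT}$.

(ii) Each client satisfies $d(p,X)>c\,d(p,z_b)$ for fewer than $\ell$ indices $b$. The masses in the definition of $B_X$ therefore sum to less than $\ell$ over $b\in I$. ∎

The algorithm uses iterative reweighting, in the manner of Clarkson [6] and Brönnimann and Goodrich [5].

**Algorithm A.** Give every center weight $1$. For $N=1,2,\dots$, perform $\lceil25k\ln n\rceil$ rounds as follows.

1. Let $y$ be the distribution on $F$ proportional to the weights. Draw a list $L$ of $N$ independent samples from $y$. Query every $X\in L^k$.
2. Call a solution a *cover* if it meets $B_X$ for every $X\in L^k$. Compute a maximal fractional packing of covers. That is, find $\xi(Y)\ge0$ with $\sum_{Y\ni z}\xi(Y)\le y(z)$ for all $z$, such that every cover meets the set $S$ of centers where equality holds.
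3. If $y(S)\le1/(2k)$, double the weights in $S$ and call the round *successful*.

Stop as soon as more than $6k\ln n$ rounds have been successful. Return the best solution queried.

Step 2 is done greedily. Find a cover avoiding the current $S$, and increase its $\xi$-value until another center enters $S$. This happens at most $n$ times. A cover is found by dynamic programming over subfamilies of the $N^k$ sets $B_X$. So a round takes time $2^{O(N^k)}\mathrm{poly}(k,n)$.

**Correctness.** Suppose $O$ were a cover in every round. Every successful round would then double a member of $O$, while multiplying the total weight by at most $1+1/(2k)$. After $r$ successful rounds, $2^{r/k}\le ne^{r/(2k)}$, which forces $r\le6k\ln n$.

So if the algorithm stops, $O$ missed some $B_X$. By Lemma 8(i), the output has ratio at most $c/(1-\varepsilon)$.

**Lemma 9.** Suppose $M$ has no reversible $c$-scattering of length $\ell$. There is $N_0=N_0(k,\ell,\varepsilon)$ such that, for every $y$, a round with $N\ge N_0$ is successful with probability at least $1/2$.

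*Proof.* Put
$$m_k=\lfloor k^2\ell/\varepsilon\rfloor+1,\qquad m_{i-1}=R(m_i),\qquad C=2k^2,\qquad N_0=2km_0(2C)^{m_0}.$$
Call a sequence of $m_{i-1}$ centers *$i$-missed* if no member of $L$ dominates a subsequence of length $m_i$. Let $e_i(L)$ be the probability that $m_{i-1}$ independent samples from $y$ are $i$-missed.

If $z$ is $i$-missed, Lemma 5 gives an index $a$ such that $z_a$ dominates $m_i$ of the other terms, while no member of $L$ does. Fix $a$ and those other terms. Since $z_a$ and the members of $L$ are $N+1$ independent samples from $y$, this event has probability at most $1/(N+1)$. Thus $\mathbb E\,e_i(L)\le m_0/(N+1)$. By Markov's inequality, with probability at least $1/2$,
$$\sum_{i=1}^ke_i(L)<(2C)^{-m_0}. \tag{2}$$

Fix $L$ satisfying (2), and suppose the round is unsuccessful. Since $y(S)\le k\sum_Y\xi(Y)$, we have $\sum_Y\xi(Y)>1/C$. Draw covers $Y_1,\dots,Y_{m_0}$ independently, with probabilities proportional to $\xi$, and write them as $k$-tuples. The law of each coordinate is at most $Cy$ pointwise.

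For a fixed $i$ and a fixed set of $m_{i-1}$ indices, the $i$-th coordinates are therefore $i$-missed with probability at most $C^{m_0}e_i(L)$. There are at most $2^{m_0}$ index sets. By (2), some outcome has no $i$-missed subsequence in coordinate $i$, for any $i$.

For this outcome, choose successively $[m_0]\supseteq I_1\supseteq\dots\supseteq I_k$ and $x_i\in L$ such that $|I_i|=m_i$ and $x_i$ dominates the $i$-th coordinates on $I_i$. Put $X=(x_1,\dots,x_k)\in L^k$. By Lemma 8(ii), at most $k^2\ell/\varepsilon<m_k$ of the tuples $Y_b$ with $b\in I_k$ meet $B_X$. But all of them are covers, a contradiction. ∎

**Proof of Theorem 2.** If $c>\rho(\mathcal M)$, Lemma 9 applies with one $\ell$ for the whole class. By the Azuma–Hoeffding inequality, with probability at least $1-n^{-3}$ at least a quarter of the rounds with $N=N_0$ succeed, unless the algorithm has already stopped. In either case it stops by the end of that phase.

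Choose $c$ and $\varepsilon$ so that $c/(1-\varepsilon)$ is the desired ratio. The exponent of $n$ in the running time is an absolute constant. The inequalities are Proposition 7. ∎

## 5. A truncation lemma

Both parts of Theorem 1 must handle very large ratios of distances. Fix $k$ and $\varepsilon\in(0,1)$, and put $\Lambda=2^{k+5}/\varepsilon$. For a solution $X$ and a distribution $\pi$ on clients with $d(p,X)>0$, define
$$\phi_{X,\pi}(Y)=\mathbb E_{p\sim\pi}\min\Bigl\{\Lambda,\frac{d(p,Y)}{d(p,X)}\Bigr\}.$$

**Lemma 10.** Let $X_1,\dots,X_m$ be solutions, where $m\ge k2^{k+2}$. There is $J\subseteq[m]$ with $|J|\ge m/2$ and the following property. Whenever $\phi_{X,\pi}(X_b)\le1$ for all but at most $k$ indices $b\in[m]$, there is $w\ge0$ with
$$w\cdot d_X\ge1-\varepsilon,\qquad w\cdot d_{X_b}\le\phi_{X,\pi}(X_b)\le\Lambda\quad\text{for all }b\in J.$$

*Proof.* We start with a variant of the recursive robust median argument of Jubran et al. [11].

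*Claim.* Among any $s\ge1$ tuples of $j$ centers each, there is a tuple $Y$ such that, for every client $p$, at least $s/2^j$ of the tuples $Y'$ satisfy $d(p,Y)\le6d(p,Y')$.

We use induction on $j$. The case $j=0$ is trivial, with $d(p,\emptyset)=\infty$. For $j\ge1$, take a ball around a center $z$, of minimum radius $r$, that meets at least $s/2$ of the tuples. From each tuple meeting it, delete one entry in the ball. Apply induction to these shortened tuples, and let $Y$ be the original of the selected one. Consider a client $p$.

- Suppose $d(p,z)\le2r$, so that $d(p,Y)\le3r$. Fewer than $s/2$ tuples have an entry at distance less than $r/2$ from $p$. Otherwise, a ball around one such entry would contradict the minimality of $r$. All the other tuples satisfy the inequality.
- Suppose $d(p,z)>2r$. Then the distances from $p$ to the deleted entries agree within a factor $3$. So the inequality extends from the shortened tuples to the originals. It holds for at least $(s/2)/2^{j-1}$ of them.

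This proves the claim.

Apply the claim repeatedly to the tuples $X_b$ not yet selected, until at least $m/2$ are selected. Let $J$ index them. For each $b\in J$ and each client $p$, at least $m/2^{k+1}$ indices $b'$ satisfy $d(p,X_b)\le6d(p,X_{b'})$.

Now take $X,\pi$ as in the statement. Let $G=\{b:\phi_{X,\pi}(X_b)\le1\}$. Let $H$ be the set of clients in the support of $\pi$ with $d(p,X_b)>\Lambda d(p,X)$ for some $b\in J$. Each $p\in H$ has $d(p,X_{b'})/d(p,X)>\Lambda/6$ for at least $m/2^{k+1}-k\ge m/2^{k+2}$ indices $b'\in G$. Hence
$$\pi(H)\cdot\frac m{2^{k+2}}\cdot\frac\Lambda6\le\sum_{b'\in G}\phi_{X,\pi}(X_{b'})\le m,$$
so $\pi(H)\le\varepsilon$. Set $w(p)=\pi(p)/d(p,X)$ on the support of $\pi$ outside $H$, and $w(p)=0$ elsewhere. ∎

## 6. Algorithm B: ratio $\gamma+\varepsilon$

Fix $1\le c\le4$ and $0<\varepsilon\le1/10$. This range suffices because $\gamma\le3$. Put $\theta=(1-\varepsilon)/c$ and $\phi_X=\phi_{X,\pi_X}$. Each query $X$ assigns to every tuple $Y\in F^k$ the loss
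$$\mathrm{loss}_X(Y)=\min\Bigl\{1,\ \max\Bigl\{0,\ \frac{\phi_X(Y)-\theta+\varepsilon}{\varepsilon}\Bigr\}\Bigr\}.$$
Since $\phi_X(O)\le\mathrm{OPT}/f(d_X)$,
$$\mathrm{loss}_X(O)>0\quad\Longrightarrow\quad f(d_X)<\frac{\mathrm{OPT}}{\theta-\varepsilon}\le\frac{c}{1-5\varepsilon}\,\mathrm{OPT}. \tag{3}$$

We run exponential weights [14] over all of $F^k$, without listing this set. Let $L(Y)$ be the total loss of $Y$ in the current phase, and put
$$Z=\sum_{Y\in F^k}e^{-L(Y)},\qquad\mu(Y)=e^{-L(Y)}/Z.$$

**Algorithm B.** For $m=1,2,\dots$, run a phase starting from $L=0$. Put $\delta=(mk)^{-k}/m$, and perform $T=\lceil2(k+3)\ln n/\delta\rceil$ rounds as follows.

1. Draw $X_1,\dots,X_m$ independently from $\mu$.
2. Choose $k$ positions in $[m]\times[k]$ independently and uniformly. Let $X$ consist of the entries in these positions.
3. Query $X$, and add $\mathrm{loss}_X$ to $L$.

At the end of the phase, compute an estimate $\bar Z\in[Z/n,nZ]$ as described below. If $n\bar Z<1$, stop and return the best solution queried.

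### Correctness and number of queries

If the algorithm stops, then $Z<1$, so $L(O)>0$. By (3), the output has ratio at most $c/(1-5\varepsilon)$.

Suppose $c>\gamma(\mathcal M)$. Take $m\ge k2^{k+2}$ so large that $\mathcal M$ has no $c$-obstruction of width $k$ and length at least $m/2$.

For any $X_1,\dots,X_m$, some solution $X\subseteq\bigcup_aX_a$ has $\phi_X(X_b)\ge\theta$ for more than $k$ indices $b$. Indeed, otherwise Lemma 10 would give, for every such $X$, a vector $w$ with
$$w\cdot d_X\ge1-\varepsilon=c\theta>c\,w\cdot d_{X_b}$$
for all but at most $k$ indices $b\in J$. Then $(X_b)_{b\in J}$ would be a $c$-obstruction.

Step 2 touches at most $k$ of the tuples. So, with probability at least $(mk)^{-k}$, some untouched $X_b$ has $\mathrm{loss}_X(X_b)=1$. Conditional on the positions and on $X$, each untouched tuple has law $\mu$. It follows that
$$\mathbb E_X\,\mathbb E_{Y\sim\mu}\,\mathrm{loss}_X(Y)\ge\delta.$$

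Since $e^{-x}\le1-x/2$ on $[0,1]$, each round multiplies $Z$ by at most $1-\delta/2$ in expectation. At the end of this phase, $\mathbb EZ\le n^ke^{-\delta T/2}\le n^{-3}$. With probability at least $1-1/n$ we have $Z<n^{-2}$, and the algorithm stops. By then it has made $g(k)\log n$ queries.

### Implementation

Initially $\mu$ is uniform. Suppose the phase has queried $X^1,\dots,X^t$, where $t\ge1$. Give the pair $(s,p)$ probability $\pi_{X^s}(p)/t$. On the support of this probability space, associate with each center $x$ the function
$$g_x(s,p)=\min\Bigl\{1,\frac{d(p,x)}{\Lambda\,d(p,X^s)}\Bigr\}.$$

Put $\tau=\varepsilon\ln n/(k\Lambda T)$. This is bounded below by a positive function of $k,m,\varepsilon$. Greedily choose a maximal set $Q$ of centers whose functions have pairwise $L_1$-distance greater than $\tau$. Assign each center $x$ a representative $\bar x\in Q$ with $\|g_x-g_{\bar x}\|_1\le\tau$.

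For $Y=(y_1,\dots,y_k)$, write $\bar Y=(\bar y_1,\dots,\bar y_k)$. The loss is a $(1/\varepsilon)$-Lipschitz function of $\phi$, so
$$|L(Y)-L(\bar Y)|\le\frac{\Lambda t}\varepsilon\sum_{i=1}^k\|g_{y_i}-g_{\bar y_i}\|_1\le\ln n .$$

Enumerate $Q^k$, counting how many centers each representative stands for. This computes $\bar Z=\sum_Ye^{-L(\bar Y)}\in[Z/n,nZ]$. It also lets us propose $Y$ with probability $e^{-L(\bar Y)}/\bar Z$. Accept the proposal with probability
$$e^{L(\bar Y)-L(Y)}/n\in[n^{-2},1].$$
The accepted sample has law exactly $\mu$, and the expected number of proposals is at most $n^2$.

It remains to bound $|Q|$. We use the following theorem of Mendelson and Vershynin [15]. Say that a class of $[0,1]$-valued functions *$\sigma$-shatters* $\omega_1,\dots,\omega_D$ if there are levels $h_j$ such that, for every $I\subseteq[D]$, some function is at most $h_j$ at $\omega_j$ for $j\in I$ and at least $h_j+\sigma$ for $j\notin I$.

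> There are absolute constants $C_0,c_0>0$ such that, for any probability measure and $0<\tau<1$, every subset of the class that is $\tau$-separated in $L_2$ has size at most $(2/\tau)^{C_0D}$. Here $D$ is the largest size of a $c_0\tau$-shattered set.

Separation in $L_1$ implies separation in $L_2$, so this applies to $Q$.

Suppose the functions $g_x$ $\sigma$-shatter pairs $(s_j,p_j)$ at levels $h_j$. Then $0\le h_j\le1-\sigma$. Put $r_j=\Lambda h_j\,d(p_j,X^{s_j})$. A value at most $h_j$ means $d(p_j,x)\le r_j$. A value at least $h_j+\sigma$ implies $d(p_j,x)>(1+\sigma)r_j$. So the clients $p_j$ are $(1+\sigma)$-shattered.

For a tame class, $|Q|$ is therefore bounded independently of $n$. The phases up to the value of $m$ chosen above take expected FPT time, and Markov's inequality bounds the time with probability at least $9/10$. Taking $c$ close to $\gamma$ and $\varepsilon$ small proves **Theorem 1(a)**. ∎

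## 7. Lower bounds

### Proof of Theorem 1(b)

Obstructions play the role that approximate fingerprints play in Angluin's lower bounds for learning [3]. We hide one solution in each of many copies of an obstruction, so that a query reveals nothing unless it guesses many of the hidden solutions at once.

**The gadget.** Choose $c_1>c$ and $h$ such that $\mathcal M$ has arbitrarily long $c_1$-obstructions of width $h$. Choose $\varepsilon>0$ with
$$c(1/c_1+\varepsilon)<1-\varepsilon,$$
and put $\Lambda=2^{h+5}/\varepsilon$.

Apply Lemma 10, with $h$ in place of $k$, to an obstruction of length $2m$. For each $X$, use $\pi(p)\propto w(p)d(p,X)$, where $w$ is provided by the obstruction. Then $\phi_{X,\pi}(X_b)\le w\cdot d_{X_b}/w\cdot d_X<1/c_1$ for all but at most $h$ indices.

After renumbering, we obtain $X_1,\dots,X_m$ with the following property. Each nonempty $X\subseteq\bigcup_bX_b$ with $|X|\le h$ has a vector $v_X\ge0$ and a set $E_X\subseteq[m]$ of size at most $h$ such that
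$$v_X\cdot d_X\ge1-\varepsilon,\qquad v_X\cdot d_{X_b}\le\begin{cases}1/c_1,&b\notin E_X,\\ \Lambda,&b\in E_X.\end{cases} \tag{4}$$

By Carathéodory's theorem for cones, each $v_X$ may be taken to have at most $m+1$ nonzero entries. Delete all centers outside $\bigcup_bX_b$ and all clients outside these supports. At most $hm+(m+1)(hm)^h$ points remain.

**The instances.** Fix $t\ge1$, and put $K=(h+1)t$ and $k=hK$. Take $K$ copies of the gadget, at mutual distance greater than its diameter. This space belongs to $\mathcal M$, and $n=O_t(m^{h+1})$.

A *test* is a vector
$$\frac1t\sum_{j\in I}v^{(j)}_{Y_j},$$
where $I$ is a set of $t$ copies, $Y_j$ is a nonempty set of at most $h$ centers in copy $j$, and the superscript places the vector in that copy. For $a\in[m]^K$, the test is *$a$-allowed* if at most $\varepsilon t/\Lambda$ indices $j\in I$ have $a_j\in E_{Y_j}$.

We also count as tests, always allowed, the unit vectors multiplied by $\varepsilon/D$, where $D$ is the diameter of the whole space. Define monotone norms
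$$f_a(z)=\max_{v\ a\text{-allowed}}v\cdot|z|,\qquad f_*(z)=\max_{v\text{ a test}}v\cdot|z|.$$
Their oracles return the first maximizing test in a fixed order.

Opening $X_{a_j}$ in copy $j$ shows, by (4), that
$$\mathrm{OPT}(f_a)\le1/c_1+\varepsilon. \tag{5}$$

Now let $Y$ be any solution. At most $k/(h+1)=ht$ copies contain more than $h$ of its centers, so at least $t$ copies contain at most $h$. In such a copy $j$, let $Y_j$ be these centers, or one arbitrary center if there are none. The copies are far apart, so $d(p,Y)\ge d(p,Y_j)$ for all clients $p$ of copy $j$. The resulting test gives
$$f_*(d_Y)\ge1-\varepsilon. \tag{6}$$

**Indistinguishability.** For uniformly random $a$, a fixed test fails to be $a$-allowed with probability at most $2^t(h/m)^{\varepsilon t/\Lambda}$.

Fix the random bits of an algorithm making at most $N$ queries, and run it on $f_*$. Treat its output $d_Y$ as one more query. If all the returned tests are $a$-allowed, the run on $f_a$ is identical. In that case (5) and (6) give
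$$f_a(d_Y)=f_*(d_Y)>c\,\mathrm{OPT}(f_a).$$
Averaged over $a$, the success probability is therefore at most
$$(N+1)\,2^t(h/m)^{\varepsilon t/\Lambda}.$$

Put $\alpha=\varepsilon/(2\Lambda h(h+1)^2)$. If $N=O_k(n^{\alpha k})$, then $N=O_t(m^{\varepsilon t/(2\Lambda)})$, and this probability tends to $0$ as $m\to\infty$. This holds for every $k=h(h+1)t$. ∎

### Explicit objectives

When obstructions of width one can be constructed efficiently, no oracle is needed. We use the following theorem of Guruswami, Ren and Sandeep [10]. For every fixed $r$, it is W[1]-hard, parameterized by the number of variables, to distinguish satisfiable binary constraint systems from those that are not *$r$-list satisfiable*. A system is $r$-list satisfiable if each variable can be given at most $r$ values so that every constraint is satisfied by some pair of listed values.

**Proposition 11.** Let $\mathcal M$ be closed, and let $1<\lambda\le\lambda'$ be constants. Suppose there are spaces with centers $x_1,\dots,x_m$ and vectors $w_a\ge0$ satisfying
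$$\lambda\le w_a\cdot d_{x_a}\le\lambda',\qquad w_a\cdot d_{x_b}\le1\quad(b\ne a).$$
Suppose that, for each fixed $t$, one can construct these vectors in time $\mathrm{poly}(m,K)$, together with a member of $\mathcal M$ consisting of $K$ copies at mutual distance at least $t\Delta$. Here $\Delta$ is the diameter of one copy.

Then every ratio below $\lambda$ is W[1]-hard on $\mathcal M$, even when $f$ is the maximum of an explicit list of nonnegative weighted sums.

*Proof.* Take a constraint system with at most one constraint per pair of variables, and assume each constraint has a satisfying pair. Create one copy for each constraint. Index its centers by the satisfying pairs, and delete surplus centers. Let $k$ be the number of constraints. List two kinds of weight vector:

- each $w_a$, in each copy;
- for each variable, each choice of $t$ distinct constraints containing it, and each choice of satisfying pairs that give it $t$ distinct values, the sum of the $t$ corresponding vectors.

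The list has polynomial size for fixed $t$. Delete clients that appear in no listed vector.

A satisfying assignment selects one center per copy. It selects at most one of the $t$ pairs in any vector of the second kind. So its cost is at most $t-1+\lambda'$.

Conversely, consider a solution of cost below $t\lambda$. Since $\|w_a\|_1\Delta\ge\lambda$, the first kind of vector forces a center in every copy, hence exactly one. The second kind ensures that the selected pairs give each variable fewer than $t$ values. The system is therefore $t$-list satisfiable.

The gap $t\lambda/(t-1+\lambda')$ tends to $\lambda$ as $t\to\infty$. ∎

If, up to a common factor, each $w_a$ is the indicator of one client, the objective is exactly socially fair $k$-median: $\max_i\sum_{p\in P_i}d(p,X)$ for given groups $P_i$.

## 8. Concrete classes

### Proof of Theorem 4

**Lower bounds.** For general metrics, set $d(p_a,x_a)=3$ and $d(p_a,x_b)=1$ for $a\ne b$. Put distance $2$ between distinct clients and between distinct centers.

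For $\ell_q$, let $m$ be a power of two. Let $x_a$ be the rows of an $m\times m$ Hadamard matrix, and put $p_a=-x_a$. Then
$$\|p_a-x_a\|_q=2m^{1/q},\qquad\|p_a-x_b\|_q=2(m/2)^{1/q}\quad(b\ne a).$$

These examples give $\gamma\ge3$ and $\gamma\ge2^{1/q}$, respectively. Proposition 11 gives the W[1]-hardness.

**Upper bounds.** We already know that $\rho\le3$. Suppose $\ell_2$ had arbitrarily long reversible $c$-scatterings for some $c>\sqrt2$. By (1) and Ramsey's theorem, for all $m$ and $\eta>0$ there would be one, $x_0,\dots,x_m$, with all squared pairwise distances in some interval $[D,(1+\eta)D]$.

Let $z$ be the centroid of $x_1,\dots,x_m$. With averages taken over $b,b'\in[m]$, put
$$V=\operatorname{avg}\|x_b-z\|^2=\tfrac12\operatorname{avg}\|x_b-x_{b'}\|^2\ge(1-1/m)D/2.$$
For every point $u$ we have $\operatorname{avg}\|u-x_b\|^2=\|u-z\|^2+V$. Taking $u=x_0$ gives
$$\|x_0-z\|^2\le(1+\eta)D-V\le(1+\eta')V,$$
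where $\eta'\to0^+$ as $\eta\to0$ and $m\to\infty$. Hence every point $p$ satisfies
$$\|p-x_0\|^2\le2\|p-z\|^2+2\|x_0-z\|^2\le2(1+\eta')\operatorname{avg}\|p-x_b\|^2 .$$
Once $2(1+\eta')<c^2$, this contradicts the existence of $p_0$. Thus $\rho(\ell_2)\le\sqrt2$.

For $1\le q\le2$, Schoenberg's theorem [16] says that the metric $\|x-y\|_q^{q/2}$ embeds isometrically in Hilbert space. A reversible $c$-scattering becomes a reversible $c^{q/2}$-scattering. So $\rho(\ell_q)\le2^{1/q}$.

**Tameness.** Let $1\le q<\infty$, and suppose $\ell_q$ had arbitrarily long $\beta$-shattered sequences for some $\beta>1$. Comparing the centers for $I=[D]$ and $I=[D]\setminus\{j'\}$ gives $2r_j>(\beta-1)r_{j'}$ for $j\ne j'$. After passing to a long subsequence and rescaling, we may assume that all $r_j\in[\beta^{-1/2},1]$.

Let $x_a$ be a center for $I=[a]$. Then
$$\|p_j-x_a\|\le1\quad(j\le a),\qquad\|p_j-x_a\|\ge\sqrt\beta\quad(j>a).$$
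All these points lie within distance $2$ of $p_1$. So an ultrapower of $\ell_q$, which is an $L_q$ space, contains infinite bounded sequences satisfying the same inequalities.

The Krivine–Maurey theorem [13] says that, for bounded sequences in $L_q$, the two iterated ultrafilter limits of $\|p_j-x_a\|$ coincide. Here one is at most $1$ and the other is at least $\sqrt\beta$, a contradiction. ∎

**Robust $(k,z)$-Clustering.** The objective $\max_i\sum_{p\in P_i}w(p)d(p,X)^z$ is the $z$-th power of a monotone norm. Also, the proof of Proposition 11 works unchanged with $z$-th powers of distances. So the FPT threshold for this problem in discrete Euclidean space is exactly $2^{z/2}$, closing the gap left in [2]. The upper bound $\sqrt2+\varepsilon$ also covers discrete Euclidean $k$-center and $k$-supplier; I do not claim that it is tight for them.

### Proof of Corollary 3

If $\rho=1$, Theorem 2 gives an EPAS. If $\rho>1$, then $\gamma>1$ by Proposition 7, and Theorem 1(b) excludes an EPAS.

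The criterion includes all classes whose scatter dimension is bounded at every scale. Indeed, in a reversible $c$-scattering satisfying (1), the numbers $d(p_a,x_a)$, except possibly the last, lie between $\kappa\Delta/2$ and $c\Delta/(c-1)$. On a long subsequence they agree within a factor $\sqrt c$. After rescaling, that subsequence is an $\varepsilon$-scattering in the sense of [1], for every $\varepsilon<\sqrt c-1$.

It remains to give a class with $\rho=1$ and unbounded algorithmic scatter dimension. Turn a bipartite client–center graph into a *block* by assigning distance $1$ to edges, $3$ to other client–center pairs, and $2$ within each side. Given a family of such graphs, consider all spaces formed from subsets of blocks, where distances between different blocks are given by an ultrametric $u$ on the blocks with values at least $3$. This class is closed.

*Three centers in distinct blocks never form a reversible $1$-scattering.* Suppose $d(p,x_1)>\max\{d(p,x_2),d(p,x_3)\}$. This maximum is at least $u(x_2,x_3)\ge3$, so $p$ lies outside the block of $x_1$. The ultrametric inequality then gives $u(x_1,x_2)=d(p,x_1)>u(x_2,x_3)$. The reverse direction gives the opposite inequality.

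Now let the centers of a block be the leaves of a rooted binary tree. Let its clients be copies of the nodes, each adjacent to the leaves below it. Three centers in one block cannot form a reversible $1$-scattering either. That would require one subtree containing $x_2,x_3$ but not $x_1$, and another containing $x_1,x_2$ but not $x_3$. Among any five centers, three lie in one block or in three distinct blocks. Hence $\rho=1$.

On the other hand, play the game of [1] with radius $1$ on a complete binary tree. Whichever leaf the center player chooses below the last requested node, request the child of that node that is not above this leaf. The game lasts as long as the height of the tree. So the algorithmic scatter dimension is unbounded. ∎

### The two invariants can differ

Use blocks whose centers are integers and whose clients are half-lines, with adjacency given by containment. The half-lines $(a,\infty)$ and $(-\infty,a)$ show that $\rho=3$, so $\gamma\ge3/2$. Balls around clients, restricted to centers, form a union of two laminar families. Shattered sequences therefore have length at most $2$, and the class is tame.

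To see that $\gamma\le3/2$, take a long obstruction of width $k$. Pass to a long subsequence in which each coordinate either stays in one block or visits distinct blocks. Build a solution $X$ as follows.

- For each coordinate visiting distinct blocks, use Lemma 5 with $c=1$ and $\ell=3$ to choose a dominating center, passing to a further subsequence.
- In a block where at least two coordinates stay, choose the leftmost and rightmost of their centers.
- In a block where exactly one coordinate stays, choose the median of its centers.

For any client $p$, we have $d(p,X)\le d(p,X_b)$ for all but $O(k)$ indices, unless $p$ lies in a block of the last kind and $d(p,X)=3$. In that case $d(p,X_b)\ge3$ for at least half the indices, up to $O(k)$ exceptions, and $d(p,X_b)\ge1$ always. So
$$d_X\le(3/2+o(1))\operatorname{avg}_bd_{X_b},$$
even after any $k$ indices are omitted. Thus $\gamma=3/2$. On this class Algorithm B attains the optimal ratio $3/2+\varepsilon$, although there are arbitrarily long scatterings of every ratio below $3$.

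## References

1. F. Abbasi, S. Banerjee, J. Byrka, P. Chalermsook, A. Gadekar, K. Khodamoradi, D. Marx, R. Sharma, J. Spoerhase. Parameterized approximation schemes for clustering with general norm objectives. FOCS 2023; arXiv:2304.03146.
2. The same authors. Parameterized approximation for robust clustering in discrete geometric spaces. ICALP 2024; arXiv:2305.07316.
3. D. Angluin. Negative results for equivalence queries. *Machine Learning* 5 (1990).
4. R. Bourneuf, M. Pilipczuk. Bounding ε-scatter dimension via metric sparsity. SODA 2025; arXiv:2410.10191.
5. H. Brönnimann, M. Goodrich. Almost optimal set covers in finite VC-dimension. *Discrete Comput. Geom.* 14 (1995).
6. K. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. *J. ACM* 42 (1995).
7. H. Dai, S. Li, S. Peng. On tight FPT time approximation algorithms for k-clustering problems. 2026.
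8. A. Filtser, H. Le, N. Mählmann, Ma. Pilipczuk, Mi. Pilipczuk. Fatness and flatness. arXiv:2607.21474.
9. D. Goyal, R. Jaiswal. Tight FPT approximation for socially fair clustering. *Inform. Process. Lett.* (2023).
10. V. Guruswami, X. Ren, S. Sandeep. Baby PIH: Parameterized inapproximability of Min CSP. CCC 2024; arXiv:2310.16344.
11. I. Jubran, M. Tukan, A. Maalouf, D. Feldman. Sets clustering. ICML 2020; arXiv:2003.04135.
12. K. Kluk, H. Le, W. Nadara, M. Pilipczuk, H. Tierno, Vinayak. A polynomial coreset for furthest neighbor in planar metrics. arXiv:2603.28100.
13. J.-L. Krivine, B. Maurey. Espaces de Banach stables. *Israel J. Math.* 39 (1981).
14. N. Littlestone, M. Warmuth. The weighted majority algorithm. *Inform. and Comput.* 108 (1994).
15. S. Mendelson, R. Vershynin. Entropy and the combinatorial dimension. *Invent. Math.* 152 (2003).
16. I. J. Schoenberg. Metric spaces and positive definite functions. *Trans. Amer. Math. Soc.* 44 (1938).
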